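\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{defi*}{Definition}
\numberwithin{equation}{section}

\newcommand{\FN}{F_N}
\newcommand{\CL}{\mathcal L}
\newcommand{\CM}{\mathcal M}
\newcommand{\CO}{\mathcal O}
\newcommand{\cvb}{\overline{cv}_N}
\newcommand{\CVb}{\overline{CV}_N}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\loss}{loss}
\DeclareMathOperator{\Fix}{Fix}

\begin{document}

\title{The limit set of $\Out(F_N)$ in the boundary of Outer space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Guirardel found an explicit open subset of compactified Outer space on which $\Out(\FN)$ acts properly discontinuously, and he suspected that the action on its complement is minimal. We prove this for every $N\ge3$. The complement is therefore the limit set of every orbit, and every non-simplicial very small tree is a limit of one-edge free splittings. The difficulty comes from trees with many ergodic components. These components give a transverse decomposition of the graphs that approximate the tree, and we show that one can fold different parts of the decomposition together without changing the limit. As applications we determine the domain of discontinuity of $\Out(\FN)$ and the support of the hitting measure of a random walk.
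\end{abstract}

\maketitle

\section{Introduction}\label{sec: introduction}

The mapping class group of a closed hyperbolic surface acts properly discontinuously on Teichm\"uller space and minimally on the Thurston boundary \cite{FLP79}. Thus the boundary is the limit set of every orbit. Every measured foliation, however many ergodic components it has, is a limit of weighted simple closed curves.

For the action of $\Out(\FN)$ on the compactification $\CVb$ of Culler--Vogtmann Outer space \cite{CV86}, the boundary is too large to be the limit set. Let $\CO_N\subset\CVb$ consist of the simplicial trees with trivial edge stabilizers in which every nontrivial vertex group is cyclic and sits at a vertex of valence one in the quotient graph. Let $\CL_N$ be the complement of $\CO_N$. Guirardel \cite{Gui00}, who writes $\mathcal F_n$ for this complement, proved that $\CO_N$ is open and that the action on it is properly discontinuous. For $N\ge3$ he showed that $\CL_N$ contains a unique minimal closed invariant set $\CM_N$, namely the closure of the simplicial trees in $\CL_N$. He also showed that a tree of $\CL_N$ belongs to $\CM_N$ if it has at most $N-1$ ergodic measures, and on this evidence he suspected that $\CM_N=\CL_N$.

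To our knowledge the question has remained open. The restriction on ergodic measures is a real one: even arational trees can fail to be uniquely ergodic \cite{BGT24}, with roughly $2N$ ergodic measures \cite{BFK24}. We remove the restriction.

\begin{thm}\label{main}
For $N\ge3$ we have $\CM_N=\CL_N$. That is, $\Out(\FN)$ acts minimally on $\CVb\smallsetminus\CO_N$.
\end{thm}

We give two applications. The first identifies the limit set and the domain of discontinuity.

\begin{thm}\label{limit set}
Let $N\ge3$.
\begin{enumerate}
\item[(i)] For every $T\in\CVb$, the limits of sequences $T\phi_n$, with $\phi_n\in\Out(\FN)$ pairwise distinct, form exactly the set $\CL_N$.
\item[(ii)] Every invariant open subset of $\CVb$ on which the action is properly discontinuous is contained in $\CO_N$.
\item[(iii)] One-edge free splittings are dense in $\CL_N$, and so are attracting trees of fully irreducible automorphisms. Simplicial trees are dense in $\partial CV_N$.
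\end{enumerate}
\end{thm}

The second concerns subgroups and random walks. Namazi, Pettet and Reynolds \cite{NPR14} showed that a non-elementary random walk on $\Out(\FN)$ with finite first moment converges in $\CVb$ to a uniquely ergodic arational tree.

\begin{thm}\label{subgroups}
Let $N\ge3$.
\begin{enumerate}
\item[(i)] A normal subgroup of $\Out(\FN)$ that contains a fully irreducible element acts minimally on $\CL_N$. This applies to the Torelli subgroup.
\item[(ii)] Let $\mu$ be a probability measure on $\Out(\FN)$ with finite first moment for the word metric, whose support generates $\Out(\FN)$ as a semigroup. Then the support of its hitting measure is $\CL_N$.
\end{enumerate}
\end{thm}

\subsection{Folding across a transverse decomposition}

The main case of Theorem \ref{main} is that of a tree $T$ with dense orbits, say with $k$ ergodic components. Guirardel's idea is to approximate $T$ by free splittings with one edge for each component. If $k<N$, these splittings have large vertex groups and lie in $\CL_N$. If $k\ge N$, they may lie in Outer space itself, and there is no edge left to collapse.

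The way past this comes from \cite[\S\S5.5--5.6]{NPR14}, a counterpart for Outer space of a theorem of McMullen on foliations \cite{McM13}. Along a folding sequence, distinct ergodic components occupy edge-disjoint subgraphs. Moreover, near a generic point of one component, a segment spends almost none of its length in the other subgraphs. In \cite{NPR14} this transverse decomposition is used to show that the sequence moves slowly in the complex of free factors.

We use it to alter the approximating graphs. A fixed segment rarely turns from one component into another, so folding such a turn should cost almost no length. We keep folding until an element becomes elliptic at a vertex of valence at least two. The folded trees then lie in $\CL_N$ and still converge to $T$.

Some care is needed because the edges can have lengths of very different orders. A long edge may be followed by a much shorter one every time it is crossed, and then the turn between them is not rare. In that situation we fold the long edge into a subgraph of rank two, along a path that overlaps little with its nearby translates. This is where $N\ge3$ is used.

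We prove the decomposition directly for Lipschitz approximations, which exist for every tree with dense orbits. No result of \cite{NPR14} is assumed in the proof of Theorem \ref{main}.

\subsection{Outline of the paper}

Section \ref{sec: preliminaries} states the results that we quote. Section \ref{sec: decomposition} establishes the transverse decomposition and extracts from it an approximation whose edges are separated along segments. Section \ref{sec: folding} carries out the folding and proves Theorem \ref{dense orbits}, the case of dense orbits. Section \ref{sec: simplicial part} treats trees with a simplicial part and completes the proof of Theorem \ref{main}. Section \ref{sec: applications} contains the applications.

\section{Preliminaries}\label{sec: preliminaries}

\subsection{Trees}

A \emph{tree} is an $\mathbb R$-tree with a nontrivial minimal isometric action of $\FN$. It is \emph{very small} if arc stabilizers are trivial or maximal cyclic and tripod stabilizers are trivial. The very small trees form the closure $\cvb$ of the space $cv_N$ of free simplicial trees, in the topology of translation length functions $\ell_T$ \cite{CL95,BF94,Hor17}. We use the same notation for a subset of $\CVb$ and for its preimage in $\cvb$.

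A \emph{free splitting} is a simplicial tree with trivial edge stabilizers. The \emph{volume} of a simplicial tree is the total length of its quotient graph. A \emph{loop} of a graph is an edge whose endpoints coincide.

If $T_n\to T$, then any finite set of points of $T$ can be approximated in $T_n$: one can choose $p_n,q_n,\ldots$ so that $d(p_n,gq_n)\to d(p,gq)$ for all $g\in\FN$ \cite{Pau89}. Conversely, if $d(o_n,go_n)\to d(o,go)$ for all $g$, then $T_n\to T$, because
\[
\ell_T(g)=\max\{0,\ d(o,g^2o)-d(o,go)\}.
\]

We will use the following standard fact twice. In a free action on an $\mathbb R$-tree, the axes $A_g,A_h$ of two non-commuting elements satisfy
\begin{equation}\label{eq: overlap}
|A_g\cap A_h|\le \ell(g)+\ell(h).
\end{equation}
Indeed, a longer overlap would give a commutator with a fixed point.

Throughout, $\CM_N$ denotes the closure of the set of simplicial trees in $\CL_N$.

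\begin{thm}[Guirardel \cite{Gui00}]\label{guirardel}
Let $N\ge3$. The set $\CO_N$ is open in $\CVb$, and $\Out(\FN)$ acts on it properly discontinuously. The set $\CM_N$ is the unique minimal nonempty closed invariant subset of $\CL_N$.
\end{thm}

To prove Theorem \ref{main}, we must therefore show that every non-simplicial tree lies in $\CM_N$.

\subsection{Morphisms and loss}

Let $X\in cv_N$ have quotient graph $\Gamma$. We identify segments between vertices of $X$ with reduced edge paths in $\Gamma$. For such a path $P$ and an edge $x$ of $\Gamma$, let $|P|_x$ be the length that $P$ spends in $x$, and put $|P|_{\ne x}=|P|-|P|_x$.

A \emph{morphism} $h:X\to Z$ is an equivariant map that is isometric on each edge. The \emph{loss} of $P=[p,q]$ under $h$ is
\[
\loss(P)=|P|-d(h(p),h(q)).
\]
When $Z$ is very small, the bounded cancellation lemma \cite{BFH97,GJLL98} says that $h(P)$ lies within $\vol(X)$ of $[h(p),h(q)]$. Hence, for a reduced concatenation,
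\begin{equation}\label{eq: bbt}
\loss(P_1\cdots P_r)\le\sum_{j}\loss(P_j)+2(r-1)\vol(X).
\end{equation}

\subsection{Trees with dense orbits}\label{subsec: dense}

Let $T\in\cvb$ have dense orbits. We need three facts.

First, arc stabilizers in $T$ are trivial, and for every $\epsilon>0$ there are a point $p$ and a basis $a_1,\ldots,a_N$ with $\sum d(p,a_ip)<\epsilon$ \cite{LL03}. In any tree, the translates of the segments $[p,a_ip]$ cover the tree. So $\vol(S_n)\to0$ whenever simplicial trees $S_n$ converge to $T$.

Second, $T$ has a \emph{Lipschitz approximation}: there are $S_n\in cv_N$ converging to $T$ and equivariant $1$-Lipschitz maps $f_n:S_n\to T$ \cite{Hor16}; see also \cite{Gui00}.

Third, recall that a \emph{length measure} on $T$ is an $\FN$-invariant family of finite Borel measures on the arcs of $T$, compatible with restriction. The Lebesgue measure $\lambda$ is a finite sum
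\[
\lambda=\lambda^1+\cdots+\lambda^k
\]
of nonzero ergodic length measures, which are mutually singular on every arc \cite{Gui00}. Ergodicity implies that a length measure $\nu\le\lambda^i$ is a multiple of $\lambda^i$. We write $d^i(p,q)=\lambda^i([p,q])$, so that $d=\sum_i d^i$.

\section{Transverse decomposition}\label{sec: decomposition}

In this section $T$ has dense orbits and $f_n:S_n\to T$ is a Lipschitz approximation. We pass to subsequences freely. In particular, we identify all the quotients $S_n/\FN$ with one graph $G$.

\subsection{The measure carried by an edge}

Choose hyperbolic elements $\gamma,\gamma'$ with disjoint axes in $T$, and let $o$ be the midpoint of the bridge between the axes. Choose $o_n\in S_n$ with $d(o_n,go_n)\to d(o,go)$ for all $g$. Since $\vol(S_n)\to0$, we may take $o_n$ to be a vertex.

We claim that $f_n(o_n)\to o$. For every point $p$, one of $\gamma,\gamma'$ moves $p$ by $2d(p,o)$ more than it moves $o$. On the other hand, each of them moves $f_n(o_n)$ by at most as much as it moves $o_n$. The claim follows.

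After passing to a subsequence, the limit
\[
d_x(go,ho)=\lim_n\,\bigl|[go_n,ho_n]\bigr|_x
\]
exists for every edge $x$ of $G$ and all $g,h\in\FN$. These limits satisfy the triangle inequality and add up to $d(go,ho)$. Since the orbit of $o$ is dense, each $d_x$ extends continuously to an invariant pseudo-metric on $T$, and $\sum_xd_x=d$.

If $q\in[p,r]$, the triangle inequality for $d$ at $p,q,r$ is an equality, so it is an equality for every $d_x$. Thus $d_x(p,q)=\nu_x([p,q])$ for a length measure $\nu_x$, and $\sum_x\nu_x=\lambda$.

\begin{thm}\label{transverse}
The edges of $G$ can be partitioned into sets $H^0,H^1,\ldots,H^k$, with $H^1,\ldots,H^k$ nonempty, so that $\nu_x=0$ for $x\in H^0$ and $\nu_x$ is a positive multiple of $\lambda^i$ for $x\in H^i$, $i\ge1$.
\end{thm}

\begin{proof}
Let $[s,s']$ be a lift to $S_n$ of the edge $x$, and put
\[
\theta^i_{x,n}=\frac{d^i(f_n(s),f_n(s'))}{d(s,s')}.
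\]
This does not depend on the lift, and $\sum_i\theta^i_{x,n}\le1$ because $f_n$ is $1$-Lipschitz. We may assume that $\theta^i_{x,n}\to\theta^i_x$. The triangle inequality along $[go_n,ho_n]$ gives
\[
d^i\bigl(gf_n(o_n),hf_n(o_n)\bigr)\le\sum_x\theta^i_{x,n}\bigl|[go_n,ho_n]\bigr|_x .
\]
In the limit, $d^i\le\sum_x\theta^i_xd_x$ on the orbit of $o$, and hence on $T$. Summing over $i$, we obtain
\[
d\le\sum_x\Bigl(\sum_i\theta^i_x\Bigr)d_x\le d .
\]
So all these inequalities are equalities. This means that $\lambda^i=\sum_x\theta^i_x\nu_x$ for each $i$, and that $\sum_i\theta^i_x=1$ whenever $\nu_x\ne0$.

Suppose that $\nu_x\ne0$. Since $\theta^i_x\nu_x\le\lambda^i$ and the $\lambda^i$ are mutually singular, only one $\theta^i_x$ is positive. For that $i$ we have $\nu_x\le\lambda^i$, so $\nu_x$ is a multiple of $\lambda^i$, and we put $x$ in $H^i$. Each of $H^1,\ldots,H^k$ is nonempty because $\sum_x\nu_x=\lambda$.
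\end{proof}

\subsection{Separated approximations}

Consider a sequence of metrics on a fixed graph for which the ratio of the lengths of any two edges converges in $[0,\infty]$. We write $x\ll y$ if $|x|/|y|\to0$. We call $x$ and $y$ \emph{comparable} if the ratio has a positive finite limit.

\begin{defi*}
A \emph{separated approximation} of $T$ is a sequence $X_n\in cv_N$, with base vertices $o_n$ and a common quotient graph $\Gamma$, that has the following properties.
\begin{enumerate}
\item[(S1)] We have $\vol(X_n)\to0$, and $d(o_n,go_n)\to d(o,go)$ for all $g\in\FN$.
\item[(S2)] For all $g\in\FN$ and $\eta>0$ there is $r$ such that, for large $n$, the segment $[o_n,go_n]$ is a concatenation of edge paths $P_1,\ldots,P_r$ with
\[
\sum_j|P_j|_{\ne y_j}<\eta
\]
for some edges $y_1,\ldots,y_r$ of $\Gamma$.
\item[(S3)] The edge lengths are rational, their order does not depend on $n$, and their ratios converge in $[0,\infty]$. If an edge $e$ is not a loop, then each endpoint of $e$ carries a loop $b\ll e$.
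\end{enumerate}
\end{defi*}

Property (S2) says that a fixed segment breaks into boundedly many pieces, each of which spends nearly all its length in a single edge. Properties (S1) and (S2) survive if the edge lengths are multiplied by factors tending to $1$.

\begin{prop}\label{separated}
Either $T\in\CM_N$, or $T$ has a separated approximation.
\end{prop}

\begin{proof}
For $i=1,\ldots,k$ choose $x_i\in H^i$, and write $\nu_{x_i}=c_i\lambda^i$. In $S_n$, multiply the length of $x_i$ by $1/c_i$ and collapse all other edges. This gives a free splitting $Y_n$. Keeping the name $o_n$ for the image of the base point, we have
\begin{equation}\label{eq: colours}
\bigl|[go_n,ho_n]\bigr|_{x_i}\longrightarrow d^i(go,ho)\qquad(g,h\in\FN).
\end{equation}
In particular $Y_n\to T$. If infinitely many $Y_n$ lie in $\CL_N$, then $T\in\CM_N$.

Otherwise we may assume that $Y_n\in\CO_N$ for all $n$. Replace each nontrivial vertex group, which is cyclic, by a loop. This gives $X_n\in cv_N$, with a quotient graph $\Gamma$ that does not depend on $n$. Lift $o_n$ to a vertex of $X_n$. Take the new loops so short that their contribution to $[o_n,go_n]$ tends to zero for every $g$; this is possible by enumerating $\FN$. Then \eqref{eq: colours} holds in $X_n$, and (S1) follows. After perturbing the lengths and passing to a subsequence, the first sentence of (S3) holds too.

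We prove (S2). If $go=o$, take $r=1$. Otherwise use mutual singularity to find disjoint compact subsets $K_i$ of $[o,go]$ such that $K_i$ carries nearly all of $\lambda^i$ on this arc. Cut the arc into subarcs $I_1,\ldots,I_r$, each meeting at most one $K_i$. We get indices $i_1,\ldots,i_r$ with
\[
\sum_j\sum_{i\ne i_j}\lambda^i(I_j)<\eta/2 .
\]
Approximate the division points by orbit points $g_jo$, with $g_0=1$ and $g_r=g$. Cut $[o_n,go_n]$ at the projections of the points $g_jo_n$, which are vertices.

By (S1), the distance from $g_jo_n$ to $[o_n,go_n]$ converges to the distance from $g_jo$ to $[o,go]$, and the positions of the projections converge as well. So if the $g_jo$ are close enough to the division points, then for large $n$ the cuts occur in the right order. By \eqref{eq: colours}, the resulting paths satisfy (S2) with $y_j=x_{i_j}$.

It remains to prove the second sentence of (S3). An edge $e$ that is not a loop is one of the $x_i$. Let $v$ be an endpoint of $e$, and suppose that no edge at $v$ is $\ll e$. Then there is $\kappa>0$ such that all edges at $v$ have length at least $\kappa|e|$. In a reduced path, every crossing of $e$ other than the first and last is adjacent at $v$ to a crossing of a different edge. Hence every reduced edge path $P$ satisfies
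\[
|P|_e\le\frac2\kappa\,|P|_{\ne e}+2|e| .
\]
Apply this to the pieces in (S2) with $y_j=e$. For the other pieces use $|P_j|_e\le|P_j|_{\ne y_j}$. We get
\[
\limsup_n\bigl|[o_n,go_n]\bigr|_e\le(1+2/\kappa)\eta
\]
for every $g$ and every $\eta$. By \eqref{eq: colours} this forces $\lambda^i=0$, a contradiction.

So the shortest edge at $v$ is $\ll e$. It is a loop, since otherwise the same argument would give a still shorter edge at $v$.
\end{proof}

\section{Folding across the decomposition}\label{sec: folding}

\subsection{Two moves}

In this subsection $X\in cv_N$ has quotient graph $\Gamma$ and rational edge lengths. The first move is the Euclidean algorithm.

\begin{lem}\label{euclid}
Let $b$ and $c$ be distinct loops at the same vertex of $\Gamma$. There is a morphism from $X$ to a free splitting in $\CL_N$ such that
\[
\loss(P)\le2(|b|+|c|)\,t(P)
\]
for every reduced edge path $P$. Here $t(P)$ counts the places where $P$ passes directly from one of these two loops to the other.
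\end{lem}

\begin{proof}
Orient $b$ and $c$, and fold the shorter onto an initial segment of the longer. This gives a new pair of loops, in which the old ones are positive words. Since $|b|/|c|$ is rational, repeating the step leads to two loops of equal length. Fold these together. The rose $b\cup c$ has become a single loop with an infinite cyclic group at its vertex, and the rest of $\Gamma$ stays attached at that vertex. The vertex has valence at least two, so the resulting free splitting lies in $\CL_N$.

Collapsing $b\cup c$ in the source and the new loop in the target gives the same tree. So the other edges never cancel, and $\loss(P)$ is the sum of the losses of the maximal subpaths of $P$ in $b\cup c$. A power of $b$ or of $c$ loses nothing, because its image always crosses the new loop in the same direction. Now apply \eqref{eq: bbt} to the rose $b\cup c$, which has volume $|b|+|c|$.
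\end{proof}

The second move replaces an edge by a path. For an edge path $w$ in a graph, let $\bar w$ be its reverse, and let $\loss(w)$ be the length removed by tightening it.

\begin{lem}\label{slide}
Let $e$ be an edge of $\Gamma$ from $v$ to $u$. Let $W$ be a reduced edge path that avoids $e$, starts at $v$, ends at a vertex $v'$, and has length $|e|$. Assume that $v'$ carries a loop $b\ne e$. If $u\ne v'$, assume that $u$ carries a loop $c\ne e$; if $u=v'$, put $|c|=0$.

Suppose that there are $\delta\ge0$ and $C\ge2$ such that
\begin{equation}\label{eq: star}
\loss(\overline W wW)\le\delta|W|+C|w|
\end{equation}
for every nontrivial reduced closed path $w$ at $v$ that avoids $e$. Then there is a morphism from $X$ to a free splitting in $\CL_N$ such that
\[
\loss(P)\le\Bigl(\delta+2\,\frac{|b|+|c|}{|e|}\Bigr)|P|+C\,|P|_{\ne x}
\]
for every reduced edge path $P$ and every edge $x$ of $\Gamma$.
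\end{lem}

\begin{proof}
Form a graph $\Gamma'$ by replacing $e$ with an edge $e'$ from $v'$ to $u$. Sending $e$ to $We'$ and fixing the other edges gives a homotopy equivalence $\Gamma\to\Gamma'$. Collapsing $e'$ produces a free splitting $X'$ and a morphism $X\to X'$. We first estimate the loss under this morphism.

Write $P=w_0e^{\pm1}w_1\cdots e^{\pm1}w_s$, where the $w_j$ avoid $e$ and may be trivial. The crossings of $e'$ cut the image of $P$ in $\Gamma'$ into pieces of the forms
\[
w_j,\qquad w_jW,\qquad \overline Ww_j,\qquad \overline Ww_jW .
\]
Since $P$ is reduced, a piece lying between opposite crossings of $e'$ is homotopically nontrivial. So no crossing of $e'$ cancels, and the loss of $P$ is the sum of the losses of the pieces.

A piece loses at most $2|W|$ for each copy of $W$ or $\overline W$ in it. So the total loss is at most $2|P|_e$, which is at most $C|P|_{\ne x}$ when $x\ne e$. For $x=e$, note that a piece of the second or third form loses at most $2|w_j|$, and apply \eqref{eq: star} to the pieces of the fourth form. The total is at most $\delta|P|_e+C|P|_{\ne e}$.

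If $u=v'$, then $e'$ is a loop. Collapsing it creates a nontrivial group at a vertex that also carries $b$. So $X'\in\CL_N$, and we are done.

If $u\ne v'$, then $X'\in cv_N$, and in $X'/\FN$ the loops $b$ and $c$ share a vertex. Compose with the morphism of Lemma \ref{euclid}. The tightened image of $P$ in $X'$ can pass directly between $b$ and $c$ only at a collapsed crossing of $e'$. There are $s\le|P|/|e|$ such crossings, so the additional loss is at most $2(|b|+|c|)|P|/|e|$.
\end{proof}

\subsection{Choosing the move}

\begin{prop}\label{folding}
Let $N\ge3$, let $X_n$ be a separated approximation, and let $0<\delta<1$. There is a constant $C$ with the following property. After multiplying the length of at most one edge by a factor tending to $1$, there is for all large $n$ a morphism $h_n:X_n\to Z_n$ to a free splitting in $\CL_N$ such that
\begin{equation}\label{eq: goal}
\loss(P)\le2\delta|P|+C\,|P|_{\ne x}
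\end{equation}
for every reduced edge path $P$ and every edge $x$ of $\Gamma$.
\end{prop}

\begin{proof}
We suppress $n$ from the notation and distinguish three cases. In Cases 2 and 3 we apply Lemma \ref{slide} with loops $b,c\ll e$, so that $2(|b|+|c|)/|e|\le\delta$ for large $n$.

\medskip\noindent\emph{Case 1: two comparable loops $y,e$ share a vertex.}
Apply Lemma \ref{euclid} to $y$ and $e$. The number $t(P)$ is at most twice the number of crossings of either loop. Since the lengths are comparable,
\[
\loss(P)\le C\min\{|P|_y,|P|_e\}
\]
for a constant $C$ independent of $n$. For every $x$, the minimum is at most $|P|_{\ne x}$.

\medskip\noindent\emph{Case 2: two comparable edges $y,e$ share a vertex $v$ and are not both loops.}
Name them so that $|y|\le|e|$, and orient both away from $v$. Let $y$ end at $v'$ and let $e$ end at $u$. Each of $v,v',u$ is an endpoint of a non-loop among $y,e$. So (S3) provides a loop $b\ll e$ at $v'$ and, if $u\ne v'$, a loop $c\ll e$ at $u$.

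Put $W=yb^m$, where $m\ge0$ is chosen so that $|W|$ is within $|b|$ of $|e|$. Change the length of $e$ to $|W|$. Let $w$ be as in \eqref{eq: star}. If $w$ neither begins with $y$ nor ends with $\bar y$, then $\overline WwW$ is reduced. Otherwise $|w|\ge|y|$, and
\[
\loss(\overline WwW)\le4|W|\le C|w|
\]
because $y$ and $e$ are comparable. So Lemma \ref{slide} applies.

\medskip\noindent\emph{Case 3: no two edges with a common vertex are comparable.}
Starting from the vertices of $\Gamma$, add the edges one at a time in order of increasing length. Since $N\ge3$, there is a first edge $e$ whose addition creates a component of rank at least three. Just before $e$ is added, one of its endpoints $v$ lies in a component $K$ of rank exactly two.

By (S3), every vertex of $K$ carries a loop that belongs to $K$. So $K$ consists of a loop $a$ at $v$, another loop $b$ at a vertex $v'$, and a path $y$ from $v$ to $v'$ that is either trivial or a single edge. The edges of $K$ that meet $v$ are no longer than $e$ and are not comparable to it, so they are $\ll e$. If $y$ is an edge, then $b\ll y$ by (S3). Thus every edge of $K$ is $\ll e$.

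Let $u$ be the other endpoint of $e$. If $u\ne v'$, there is a loop $c\ll e$ at $u$. Indeed, use (S3) if $e$ is not a loop, and take $c=a$ if it is. Put
\[
W=a^m\,y\,b^{m'},
\]
where the positive integers $m,m'$ are chosen so that $m|a|/|e|\to\delta/4$ and $|W|/|e|\to1$. Change the length of $e$ to $|W|$.

To verify \eqref{eq: star}, pass to the universal cover of the component of $\Gamma\smallsetminus e$ that contains $v$. Lift $W$ to a segment $[p,z]$. The closed path $w$ determines a nontrivial deck transformation $g$ with $d(p,gp)=|w|$, and $\overline WwW$ tightens to a path of length $d(z,gz)$. Let $A$ be the axis of $g$, and let $\xi$ be the length of $A\cap[p,z]$. Then
\[
d(z,gz)\ge2d(z,A),\qquad |W|\le d(p,A)+\xi+d(z,A),\qquad 2d(p,A)\le|w|.
\]
Therefore
\begin{equation}\label{eq: xi}
\loss(\overline WwW)=2|W|+|w|-d(z,gz)\le2|w|+2\xi .
\end{equation}

Let $B$ be the line covering $b$ that contains the last part of $[p,z]$. It is the axis of a conjugate of $b$, and $d(p,B)=m|a|+|y|$. If $A=B$, then for large $n$
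\[
|w|\ge2m|a|\ge\delta|W|/4,\qquad\text{so}\qquad \xi\le|W|\le4|w|/\delta .
\]
If $A\ne B$, then \eqref{eq: overlap} gives $|A\cap B|\le|w|+|b|$, so for large $n$
\[
\xi\le m|a|+|y|+|w|+|b|\le\delta|W|/2+|w| .
\]
In both cases \eqref{eq: xi} yields \eqref{eq: star} with $C=4+8/\delta$, and Lemma \ref{slide} applies.
\end{proof}

\begin{thm}\label{dense orbits}
If $N\ge3$ and $T\in\cvb$ has dense orbits, then $T\in\CM_N$.
\end{thm}

\begin{proof}
By Proposition \ref{separated}, we may assume that $T$ has a separated approximation $X_n$. Fix $\delta$, and take $C$ and $h_n:X_n\to Z_n$ from Proposition \ref{folding}.

Given $g$ and $\eta$, cut $[o_n,go_n]$ as in (S2). Apply \eqref{eq: goal} to $P_j$ with $x=y_j$, and add the results using \eqref{eq: bbt}. This gives
\[
\loss([o_n,go_n])\le2\delta\,d(o_n,go_n)+C\eta+2r\vol(X_n).
\]
Here $r$ does not depend on $n$, and $C$ does not depend on $\eta$. Let $n\to\infty$ and then $\eta\to0$. Using (S1), we find that
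\[
\limsup_n\bigl|d\bigl(h_n(o_n),gh_n(o_n)\bigr)-d(o,go)\bigr|\le2\delta\,d(o,go)
\]
for every $g\in\FN$. Since $\delta$ is arbitrary, a diagonal sequence of the trees $Z_n$ converges to $T$. These trees are simplicial and lie in $\CL_N$.
\end{proof}

\section{Trees with a simplicial part}\label{sec: simplicial part}

Let $N\ge3$, and let $T\in\cvb$ be non-simplicial. By a theorem of Levitt \cite{Lev94}, $T$ decomposes as a finite graph of actions. It is the union of simplicial edges and of \emph{vertex trees} $T_v$, and the stabilizer $G_v$ of $T_v$ acts on $T_v$ with dense orbits. The vertex trees have trivial arc stabilizers, and at least one of them is not a point.

\subsection{Trivial arc stabilizers}

\begin{prop}\label{trivial arcs}
If $T$ has trivial arc stabilizers, then $T\in\CM_N$.
\end{prop}

\begin{proof}
By Theorem \ref{dense orbits}, we may assume that the decomposition has an edge. Let $T_v$ be a vertex tree that is not a point. Then $G_v$ is a free factor of rank at least two, and its minimal subtree is dense in $T_v$.

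This minimal subtree is a limit of very small simplicial $G_v$-trees $T_{v,n}$ on which the action is not free. In rank at least three, this is Theorem \ref{dense orbits}. In rank two, the subtree is dual to a measured lamination on the once-punctured torus \cite{CV91}, and we use trees dual to weighted simple closed curves.

Approximate in $T_{v,n}$ the points where the simplicial edges are attached. By \S\ref{subsec: dense} we have $\vol(T_{v,n})\to0$. So we may move these points, by distances tending to zero, to vertices with nontrivial stabilizer. Do this for a representative of each orbit of nondegenerate vertex trees, and reattach the simplicial edges equivariantly.

The resulting trees $T_n$ are minimal and simplicial. They are very small, because the groups $G_v$ are free factors and the reattached edges have trivial stabilizers. A segment $[p,gp]$ in $T$ consists of finitely many edges and finitely many segments in vertex trees, so $T_n\to T$.

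Finally, $T_n$ has a vertex with nontrivial stabilizer that meets both an edge of some $T_{v,n}$ and a reattached edge. These two edges lie in different orbits, so $T_n\in\CL_N$.
\end{proof}

\subsection{Cyclic arc stabilizers}

Call a simplicial edge of $T$ \emph{cyclic} if its stabilizer is nontrivial. We will collapse the cyclic edges and then recover them by Dehn twists. The argument is a variant of one used by Cohen and Lustig for simplicial trees \cite{CL95}.

\begin{prop}\label{cyclic arcs}
Every non-simplicial tree $T\in\cvb$ lies in $\CM_N$.
\end{prop}

\begin{proof}
Let $T_0$ be obtained from $T$ by collapsing the cyclic edges. It is non-simplicial and has trivial arc stabilizers, so $T_0\in\CM_N$ by Proposition \ref{trivial arcs}.

Let $R$ be a tree with a free action and dense orbits, such as the attracting tree of an atoroidal fully irreducible automorphism. Then $R\in\CM_N$ by Theorem \ref{dense orbits}. Since $\CM_N$ is minimal, there are rescaled translates $R_n$ of $R$ with $R_n\to T_0$. Each $R_n$ is free and lies in $\CM_N$.

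Let $Z$ be the stabilizer of a cyclic edge. Since $T$ is very small, $Z$ is maximal cyclic and $\Fix(Z)$ is an interval made of cyclic edges. Choose a generator $z$ of $Z$ and an orientation of $\Fix(Z)$. These choices can be made equivariantly, because $Z$ is its own normalizer. Note that $\ell_{R_n}(z)$ is positive and tends to zero. For an oriented edge $\varepsilon\subset\Fix(Z)$, put
\[
z_{\varepsilon,n}=z^{\pm m},\qquad m=\bigl\lfloor|\varepsilon|/\ell_{R_n}(z)\bigr\rfloor,
\]
where the sign records whether $\varepsilon$ agrees with the chosen orientation.

Fix a point $p$ in a vertex tree of $T$. If $[p,gp]$ crosses the cyclic edges $\varepsilon_1,\ldots,\varepsilon_r$ in this order, set
\[
\tau_n(g)=z_{\varepsilon_1,n}\cdots z_{\varepsilon_r,n}\,g .
\]
This is the usual multiple Dehn twist in the splitting dual to the cyclic edges. In particular $\tau_n$ is an automorphism. Let $p_n\in R_n$ approximate the image of $p$ in $T_0$. We claim that
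\begin{equation}\label{eq: twist}
d\bigl(p_n,\tau_n(g)p_n\bigr)\longrightarrow d_T(p,gp)\qquad\text{for all }g\in\FN .
\end{equation}
This will give $R_n\tau_n\to T$, and hence $T\in\CM_N$.

Fix $g$. The cyclic edges of $[p,gp]$ form arcs $J_1,\ldots,J_s$, where $J_j=[p,gp]\cap\Fix(z_j)$ and the generators $z_j$ pairwise do not commute. Then
\[
\tau_n(g)=\gamma_{1}\cdots\gamma_{s}\,g,
\]
where $\gamma_j$ is a power of $z_j$, depending on $n$, whose translation length in $R_n$ tends to $|J_j|$. Let $q_0,q_1,\ldots,q_s,q_{s+1}\in T_0$ be the images of $p,J_1,\ldots,J_s,gp$. We have
\begin{equation}\label{eq: sum}
d_T(p,gp)=\sum_{j=1}^s|J_j|+\sum_{j=0}^{s}d(q_j,q_{j+1}).
\end{equation}

Approximate $q_j$ by $q'_j\in R_n$, with $q'_0=p_n$ and $q'_{s+1}=gp_n$. For $1\le j\le s$, the element $z_j$ fixes $q_j$, so we may take $q'_j$ on the axis $A_j$ of $z_j$ in $R_n$. The segments
\[
[q'_0,q'_1],\quad[q'_1,\gamma_1q'_1],\quad\gamma_1[q'_1,q'_2],\quad\gamma_1[q'_2,\gamma_2q'_2],\quad\ldots,\quad\gamma_1\cdots\gamma_s[q'_s,q'_{s+1}]
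\]
form a path from $p_n$ to $\tau_n(g)p_n$. Their lengths converge to the terms of \eqref{eq: sum}. Ignore the segments whose lengths tend to zero. Since $R_n$ is a tree, \eqref{eq: twist} follows once we know that the overlaps of consecutive remaining segments tend to zero.

After a translation, such an overlap has one of two forms. It may lie in $A_j\cap[q'_j,q'_{j\pm1}]$. If this intersection had length bounded below along a subsequence, then $z_j$ would fix a nondegenerate initial segment of $[q_j,q_{j\pm1}]$ in $T_0$, which is impossible. Otherwise $q_j=q_{j+1}$ and the overlap lies in $A_j\cap A_{j+1}$. By \eqref{eq: overlap}, its length is then at most $\ell_{R_n}(z_j)+\ell_{R_n}(z_{j+1})$, which tends to zero. This proves \eqref{eq: twist}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The simplicial trees of $\CL_N$ lie in $\CM_N$ by definition, and the others lie in $\CM_N$ by Proposition \ref{cyclic arcs}. So $\CL_N=\CM_N$, which is minimal by Theorem \ref{guirardel}.
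\end{proof}

\section{Applications}\label{sec: applications}

\subsection{The limit set and the domain of discontinuity}

\begin{proof}[Proof of Theorem \ref{limit set}]
The set of limits in (i) is closed and invariant, and it is nonempty because $\CVb$ is compact. It is contained in $\CL_N$: for $T\in\CO_N$ this follows from proper discontinuity, and for $T\in\CL_N$ it holds because $\CL_N$ is closed and invariant. By Theorem \ref{main} it equals $\CL_N$.

By (i), each point of $\CL_N$ is a limit of its own translates by distinct elements. This proves (ii).

The one-edge free splittings and the attracting trees form two nonempty invariant subsets of $\CL_N$, so both are dense in $\CL_N$. All points of $\partial CV_N\smallsetminus\CL_N$ are simplicial. This proves (iii).
\end{proof}

\subsection{Normal subgroups and random walks}

\begin{proof}[Proof of Theorem \ref{subgroups}]
Let $H$ be a normal subgroup containing a fully irreducible element $\phi$, and let $A\subset\CL_N$ be nonempty, closed and $H$-invariant. Every conjugate of $\phi$ lies in $H$ and acts on $\CVb$ with north-south dynamics \cite{LL03}.

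If $A$ were a single point, that point would be fixed by every conjugate of $\phi$. Its $\Out(\FN)$-orbit would then have at most two elements, contrary to Theorem \ref{main}. So for each conjugate of $\phi$, the set $A$ contains a point other than the repelling tree, and therefore contains the attracting tree. These attracting trees form an $\Out(\FN)$-orbit, which is dense in $\CL_N$. Hence $A=\CL_N$. The Torelli subgroup contains fully irreducible elements \cite{CP10}, so (i) is proved.

By \cite{NPR14}, the hitting measure in (ii) is $\mu$-stationary and is concentrated on arational trees, which lie in $\CL_N$. Its support is closed and is invariant under the semigroup generated by the support of $\mu$. By Theorem \ref{main}, its support is $\CL_N$.
\end{proof}

\end{document}
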